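\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cn}{\mathscr{C}_n}
\newcommand{\ce}{\mathsf{E}}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}

\begin{document}

\title{Talagrand's influence inequality under Rademacher type 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a Banach space of Rademacher type 2 with constant $T$. We give a short proof that every function $f:\{-1,1\}^n\to E$ satisfies
$$\|f-\E f\|_2^2\le 48T^2\sum_{i=1}^n\frac{\|\partial_if\|_2^2}{1+\log\big(\|\partial_if\|_2/\|\partial_if\|_1\big)}.$$
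Cordero-Erausquin and Eskenazis obtained this vector-valued form of Talagrand's inequality with a doubly logarithmic loss, and without loss for spaces of martingale type 2. A single elementary argument gives both of their results and shows that neither the loss nor the stronger hypothesis is needed. It consists of a greedy selection of coordinates, induction on the dimension and scalar hypercontractivity.
\end{abstract}

\maketitle

\section{Introduction}

Write $[n]=\{1,\ldots,n\}$ and let $\sigma_n$ be the uniform probability measure on $\Cn=\{-1,1\}^n$. Given a real or complex Banach space $(E,\|\cdot\|_E)$ and $f:\Cn\to E$, we denote by $\E f$ the mean of $f$ and by $\|f\|_p$ its norm in $L_p(\sigma_n;E)$. The partial derivatives of $f$ are
\begin{equation*}
\forall\ \e\in\Cn,\qquad \partial_if(\e)\eqdef\frac{f(\e)-f(\e_1,\ldots,\e_{i-1},-\e_i,\e_{i+1},\ldots,\e_n)}{2},
\end{equation*}
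and we set
\begin{equation*}
\ell_i(f)\eqdef\log\big(\|\partial_if\|_2/\|\partial_if\|_1\big)\ge0,
\end{equation*}
with $\ell_i(f)=0$ when $\partial_if\equiv0$. Talagrand \cite{Tal94} proved that scalar-valued functions satisfy
\begin{equation}\label{eq:talagrand}
\|f-\E f\|_2^2\le C\sum_{i=1}^n\frac{\|\partial_if\|_2^2}{1+\ell_i(f)}
\end{equation}
with a universal constant $C$. This sharpens the discrete Poincar\'e inequality and contains the theorem of Kahn, Kalai and Linial \cite{KKL88}.

If \eqref{eq:talagrand} is to hold for $E$-valued functions, then testing it on linear functions shows that $E$ must have Rademacher type 2. This means that for some $T\in(0,\infty)$, all $n\in\N$ and all $x_1,\ldots,x_n\in E$,
\begin{equation}\label{eq:type}
\int_{\Cn}\Big\|\sum_{i=1}^n\e_ix_i\Big\|_E^2\diff\sigma_n(\e)\le T^2\sum_{i=1}^n\|x_i\|_E^2.
\end{equation}
The space has martingale type 2 with constant $M$ if \eqref{eq:type} extends to martingales, that is, if $\E\|X_n-X_0\|_E^2\le M^2\sum_{i=1}^n\E\|X_i-X_{i-1}\|_E^2$ for every $E$-valued square integrable martingale $(X_i)_{i=0}^n$. This implies \eqref{eq:type} with $T=M$, and it is a strictly stronger property \cite{Jam78}.

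\subsection{Vector-valued influence inequalities}
Ivanisvili, van Handel and Volberg \cite{IVV20} solved Enflo's problem by deriving the $E$-valued Poincar\'e inequality from \eqref{eq:type}. Building on their work, Cordero-Erausquin and Eskenazis \cite[Theorem~1]{CE23} showed that under Rademacher type 2,
\begin{equation}\label{eq:CE}
\forall\ \delta\in(0,1),\qquad \|f-\E f\|_2^2\le\frac{C(E)}{\delta}\sum_{i=1}^n\frac{\|\partial_if\|_2^2}{1+\ell_i(f)^{1-\delta}},
\end{equation}
and hence that \eqref{eq:talagrand} holds with $C=C(E)\sigma(f)$, where $\sigma(f)=\max_i\log\log(e+e^{\ell_i(f)})$. They also proved \eqref{eq:talagrand} with $C=C(E)$ under martingale type 2 \cite[Theorem~2]{CE23}, and asked whether the factor $\sigma(f)$ is needed in general. We prove both theorems at once, in the following stronger form.

\begin{theorem}[Talagrand's inequality for spaces of Rademacher type 2]\label{thm:main}
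Let $(E,\|\cdot\|_E)$ be a Banach space of Rademacher type 2 with constant $T$. Then for every $n\in\N$ and every $f:\Cn\to E$,
\begin{equation}\label{eq:main}
\|f-\E f\|_2^2\le 48T^2\sum_{i=1}^n\frac{\|\partial_if\|_2^2}{1+\log\big(\|\partial_if\|_2/\|\partial_if\|_1\big)},
\end{equation}
where terms with $\partial_if\equiv0$ are omitted.
\end{theorem}

Since $1+\ell^{1-\delta}\le2(1+\ell)$ for $\ell\ge0$ and $\sigma(f)\ge\log\log(e+1)>\frac14$, Theorem~\ref{thm:main} contains both assertions of \cite[Theorem~1]{CE23}. Taking $T=M$ gives \cite[Theorem~2]{CE23}.

The earlier proofs treat the two hypotheses by different means. Under Rademacher type, they write $f-\E f$ as an integral along the heat semigroup and estimate the integrand. This is done in \cite{CE23} with the identity of \cite{IVV20}. Ivanisvili and Stone \cite{IS24} refined that approach, allowing in the denominator any nondecreasing positive function $h$ of $\ell_i(f)$ with $\int_1^\infty h(t)t^{-2}\diff t<\infty$. The simplest version we know is due to Areshidze \cite{Are26a,Are26b}, who uses an identity involving random sets of coordinates. In each case the integral diverges at the endpoint \eqref{eq:talagrand}. Under martingale type, the endpoint is reached in \cite{CE23} either through the jump process of Eldan and Gross \cite{EG19} or through Xu's vector-valued Littlewood--Paley--Stein theorem \cite{Xu20}.

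The proof below uses no integral representation of $f$, no continuous-time process and no Orlicz norm estimate, and it does not assume the theorem of \cite{IVV20}. Apart from the Hahn--Banach theorem and the basic inequalities of Jensen and H\"older, its only input is Bonami's scalar inequality \eqref{eq:bonami}.

\subsection{A substitute for martingale type}
For $A\subseteq[n]$, let $\ce_A$ be the conditional expectation given $(\e_j)_{j\in A}$. The function $D_if\eqdef\e_i\partial_if$ does not depend on $\e_i$, and $\|D_if\|_E=\|\partial_if\|_E$ pointwise. Applying $\ce_{A\cup\{i\}}$ to the identity $f-\ce_{[n]\smallsetminus\{i\}}f=\e_iD_if$ gives
\begin{equation}\label{eq:increment}
\forall\ i\notin A,\qquad \ce_{A\cup\{i\}}f-\ce_Af=\e_i\,\ce_AD_if.
\end{equation}
Martingale type 2 would therefore bound $\|f-\E f\|_2^2$ by a multiple of $\sum_i\|\ce_{[i-1]}D_if\|_2^2$. Our main observation is that Rademacher type already suffices to keep the conditional expectation in one of the two factors.

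\begin{proposition}\label{prop:key}
Let $(E,\|\cdot\|_E)$ be a Banach space of Rademacher type 2 with constant $T$. Then for every $n\ge0$ and every $f:\Cn\to E$,
\begin{equation}\label{eq:key}
\|f-\E f\|_2^2\le16T^2\sum_{i=1}^n\|D_if\|_2\,\|\ce_{[i-1]}D_if\|_2.
\end{equation}
\end{proposition}

One factor is enough: when the coordinates are put in random order, it becomes smaller than $\|D_if\|_2$ by the full logarithm in \eqref{eq:main}.

We are not aware of an earlier occurrence of Proposition~\ref{prop:key} or of the selection argument that proves it. The other ideas are known. Averaging the coordinate martingale over all orders was used for vector-valued inequalities by Hyt\"onen and Naor \cite{HN13}, Eskenazis \cite{Esk21} and Areshidze \cite{Are26a}. The last paper also applies \eqref{eq:type} conditionally on a set of coordinates, as we do in \eqref{eq:rejected}. The estimate \eqref{eq:smoothing} appears, in greater generality, in \cite{Are26b}. Concluding with hypercontractivity and H\"older's inequality is standard; see \cite{Tal94,CL12}.

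\subsection*{Organization of the paper}
Proposition~\ref{prop:key} is proved in Section~\ref{sec:key} and Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:remarks} collects remarks on which the proofs do not depend.

\section{Martingale differences under Rademacher type}\label{sec:key}

We split the coordinates into two sets. Along the first, the martingale increments can be estimated one at a time. Rademacher type forces the second to be small, so it can be handled by induction.

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We regard $E$ as a real Banach space and argue by induction on $n$, the case $n=0$ being trivial. Let $n\ge1$ and put
\begin{equation*}
a_i\eqdef\|D_if\|_2,\qquad b_i\eqdef\|\ce_{[i-1]}D_if\|_2\le a_i,\qquad K\eqdef\sum_{i=1}^na_ib_i.
\end{equation*}
If $K=0$, then every $b_i$ vanishes and $f$ is constant by \eqref{eq:increment}. Assume that $K>0$ and let $\lambda=2T/\sqrt K$. By the Hahn--Banach theorem, there is a linear functional $\Lambda$ of norm one on $L_2(\sigma_n;E)$ with $\Lambda(f-\E f)=\|f-\E f\|_2$.

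Examine the indices $i=1,\ldots,n$ in turn, and let $A_i\subseteq[i-1]$ be the set of those accepted before $i$. \emph{Reject} $i$ if there is a function $u_i:\Cn\to E$, depending only on the coordinates in $A_i$, such that
\begin{equation}\label{eq:rule}
\|u_i\|_2=1\qquad\mbox{and}\qquad\Lambda(\e_iu_i)>\lambda a_i.
\end{equation}
Otherwise, \emph{accept} $i$. Let $A$ and $B$ be the final sets of accepted and rejected indices.

\smallskip
\noindent\emph{The accepted coordinates.} If $i\in A$, then by homogeneity $\Lambda(\e_iu)\le\lambda a_i\|u\|_2$ for every $u$ that depends only on the coordinates in $A_i$. This applies to $u=\ce_{A_i}D_if$, whose norm is at most $b_i$ because $A_i\subseteq[i-1]$. Telescoping with \eqref{eq:increment}, we obtain
\begin{equation}\label{eq:accepted}
\Lambda(\ce_Af-\E f)=\sum_{i\in A}\Lambda\big(\e_i\,\ce_{A_i}D_if\big)\le\lambda K=2T\sqrt K.
\end{equation}

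\noindent\emph{The rejected coordinates.} The functions $(u_i)_{i\in B}$ depend only on the coordinates in $A$. Once these are fixed, $\sum_{i\in B}\e_ia_iu_i$ is a Rademacher sum with constant coefficients. Applying \eqref{eq:type} to it and averaging over the coordinates in $A$ gives the last inequality in
\begin{equation}\label{eq:rejected}
\lambda\sum_{i\in B}a_i^2\stackrel{\eqref{eq:rule}}{\le}\Lambda\Big(\sum_{i\in B}\e_ia_iu_i\Big)\le\Big\|\sum_{i\in B}\e_ia_iu_i\Big\|_2\le T\Big(\sum_{i\in B}a_i^2\Big)^{1/2}.
\end{equation}
Hence $\sum_{i\in B}a_i^2\le T^2/\lambda^2=K/4$. As $0<K\le\sum_{i=1}^na_i^2$, it follows that $|B|<n$. The induction hypothesis thus applies to $f$ on each subcube obtained by fixing the coordinates in $A$, where the mean of $f$ is the value of $\ce_Af$. Since conditional expectations are contractions, it bounds the mean of $\|f-\ce_Af\|_E^2$ on that subcube by the mean of $16T^2\sum_{i\in B}\|D_if\|_E^2$. Averaging over the subcubes,
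\begin{equation}\label{eq:remainder}
\|f-\ce_Af\|_2^2\le16T^2\sum_{i\in B}a_i^2\le4T^2K.
\end{equation}

Finally, \eqref{eq:accepted} and \eqref{eq:remainder} yield
\begin{equation*}
\|f-\E f\|_2=\Lambda(\ce_Af-\E f)+\Lambda(f-\ce_Af)\le4T\sqrt K,
\end{equation*}
which is \eqref{eq:key}.
\end{proof}

\section{The influence inequality}\label{sec:main}

Bonami's hypercontractive inequality \cite{Bon70} (see also \cite[Chapter~9]{OD14}) states that every $g:\Cn\to\R$, with Walsh expansion $g(\e)=\sum_{S\subseteq[n]}\widehat g(S)\prod_{j\in S}\e_j$, satisfies
\begin{equation}\label{eq:bonami}
\forall\ t\in[0,1],\qquad\sum_{S\subseteq[n]}t^{|S|}\,\widehat g(S)^2\le\|g\|_{1+t}^2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U_1,\ldots,U_n$ be independent and uniform on $[0,1]$, and let $J_i=\{j:U_j<U_i\}$. Apply Proposition~\ref{prop:key} with the coordinates listed by increasing value of $U_i$, and take the expectation $\E_U$ over these variables. This gives
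\begin{equation}\label{eq:averaged}
\|f-\E f\|_2^2\le16T^2\sum_{i=1}^n\|\partial_if\|_2\;\E_U\|\ce_{J_i}D_if\|_2.
\end{equation}
Fix $i$ with $\partial_if\not\equiv0$, and write $g=\|D_if\|_E$ and $\ell=\ell_i(f)$. By convexity of the norm, $\|\ce_{J_i}D_if\|_E\le\ce_{J_i}g$ pointwise, and by Parseval's identity $\|\ce_{J_i}g\|_2^2=\sum_{S\subseteq J_i}\widehat g(S)^2$. Given $U_i=t$, a set $S\not\ni i$ is contained in $J_i$ with probability $t^{|S|}$. Therefore
\begin{equation}\label{eq:smoothing}
\E_U\big[\|\ce_{J_i}D_if\|_2^2\ \big|\ U_i=t\big]\le\sum_{S\not\ni i}t^{|S|}\,\widehat g(S)^2\stackrel{\eqref{eq:bonami}}{\le}\|g\|_{1+t}^2.
\end{equation}
H\"older's inequality with $\theta=\frac{1-t}{1+t}\ge\frac{1-t}{2}$ shows that $\|g\|_{1+t}\le\|g\|_1^\theta\|g\|_2^{1-\theta}\le\|g\|_2\,e^{-(1-t)\ell/2}$. Taking square roots in \eqref{eq:smoothing}, using Jensen's inequality and integrating in $t$, we get
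\begin{equation*}
\E_U\|\ce_{J_i}D_if\|_2\le\|g\|_2\int_0^1e^{-(1-t)\ell/2}\diff t\le\|g\|_2\min\Big\{1,\frac2\ell\Big\}\le\frac{3\|\partial_if\|_2}{1+\ell_i(f)}.
\end{equation*}
Substituting this in \eqref{eq:averaged} proves \eqref{eq:main}.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:remarks}

\subsection{The constant}
For $f(\e)=\sum_i\e_ix_i$, every $\ell_i(f)$ vanishes and \eqref{eq:talagrand} reduces to \eqref{eq:type}. So if $T$ is the least constant in \eqref{eq:type}, the best constant $C$ in the $E$-valued inequality \eqref{eq:talagrand} lies between $T^2$ and $48T^2$. For $E=L_p$ with $2\le p<\infty$ it is of order $p$, whereas the bound in \cite{CE23} is of order $p^2$.

\subsection{Orlicz norms}
The paper \cite{CE23} also contains variants of its two theorems in terms of Orlicz norms. These are separate statements and do not follow from Theorem~\ref{thm:main}. For the Rademacher type variant \cite[Theorem~6]{CE23} we refer to \cite{CE23,Are26b}. The martingale type variant \cite[Theorem~7]{CE23} reads
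\begin{equation}\label{eq:orlicz}
\|f-\E f\|_2^2\le C(E)\sum_{i=1}^n\|\partial_if\|_{\psi}^2,
\end{equation}
where $\|\cdot\|_\psi$ is the Orlicz norm of a fixed Young function $\psi$ equal to $x^2/\log(e+x)$ for large $x$.

It too has a short proof by random ordering. Martingale type 2, \eqref{eq:increment} and \eqref{eq:smoothing} give
\begin{equation*}
\|f-\E f\|_2^2\le M^2\sum_{i=1}^n\E_U\|\ce_{J_i}D_if\|_2^2\le M^2\sum_{i=1}^n\int_0^1\|\partial_if\|_{2-s}^2\diff s.
\end{equation*}
It remains to bound $\int_0^1\|g\|_{2-s}^2\diff s$ for $g\ge0$ with $\|g\|_\psi=1$. Writing $\lesssim$ for inequality up to a constant depending only on $\psi$, we have $\E[g^2/\log(e+g)]\lesssim1$. Since $(e+g)^s\ge s\log(e+g)$,
\begin{equation*}
\forall\ s\in(0,1),\qquad\E g^{2-s}\le1+4\,\E\big[g^2(e+g)^{-s}\big]\lesssim1/s.
\end{equation*}
Thus $\|g\|_{2-s}^s\lesssim s^{-s}\lesssim1$, and so $\|g\|_{2-s}^2=\|g\|_{2-s}^s\,\E g^{2-s}\lesssim1+\E[g^2(e+g)^{-s}]$. As $\int_0^1(e+g)^{-s}\diff s\le1/\log(e+g)$, integration in $s$ finishes the proof of \eqref{eq:orlicz}.

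In Proposition~\ref{prop:key} a rejected coordinate is charged its full $L_2$ norm, which can be much larger than its Orlicz norm. Our argument therefore leaves open the case $s=2$ of \cite[Question~1]{CE23}, which may be stated as follows.

\begin{question}
Does \eqref{eq:orlicz} hold for every Banach space of Rademacher type 2?
\end{question}

\begin{thebibliography}{Are26b}

\bibitem[Are26a]{Are26a}
N.~Areshidze, \emph{Rademacher type and Enflo type revisited}, preprint (2026), arXiv:2609.32666.

\bibitem[Are26b]{Are26b}
N.~Areshidze, \emph{On Talagrand type}, preprint (2026), arXiv:2609.35899.

\bibitem[Bon70]{Bon70}
A.~Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier (Grenoble) \textbf{20} (1970), no.~2, 335--402.

\bibitem[CE23]{CE23}
D.~Cordero-Erausquin and A.~Eskenazis, \emph{Talagrand's influence inequality revisited}, Anal. PDE \textbf{16} (2023), no.~2, 571--612; arXiv:2010.11583.

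\bibitem[CL12]{CL12}
D.~Cordero-Erausquin and M.~Ledoux, \emph{Hypercontractive measures, Talagrand's inequality, and influences}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. \textbf{2050}, Springer, 2012, 169--189.

\bibitem[EG19]{EG19}
R.~Eldan and R.~Gross, \emph{Concentration on the Boolean hypercube via pathwise stochastic analysis}, arXiv:1909.12067 (2019).

\bibitem[Esk21]{Esk21}
A.~Eskenazis, \emph{On Pisier's inequality for UMD targets}, Canad. Math. Bull. \textbf{64} (2021), no.~2, 282--291.

\bibitem[HN13]{HN13}
T.~Hyt\"onen and A.~Naor, \emph{Pisier's inequality revisited}, Studia Math. \textbf{215} (2013), no.~3, 221--235.

\bibitem[IS24]{IS24}
P.~Ivanisvili and Y.~Stone, \emph{The KKL inequality and Rademacher type 2}, Discrete Anal. 2024:2, 14~pp.

\bibitem[IVV20]{IVV20}
P.~Ivanisvili, R.~van Handel and A.~Volberg, \emph{Rademacher type and Enflo type coincide}, Ann. of Math. (2) \textbf{192} (2020), no.~2, 665--678.

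\bibitem[Jam78]{Jam78}
R.~C.~James, \emph{Nonreflexive spaces of type 2}, Israel J. Math. \textbf{30} (1978), 1--13.

\bibitem[KKL88]{KKL88}
J.~Kahn, G.~Kalai and N.~Linial, \emph{The influence of variables on Boolean functions}, Proc. 29th Annual Symposium on Foundations of Computer Science, 1988, 68--80.

\bibitem[O'D14]{OD14}
R.~O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem[Tal94]{Tal94}
M.~Talagrand, \emph{On Russo's approximate zero-one law}, Ann. Probab. \textbf{22} (1994), no.~3, 1576--1587.

\bibitem[Xu20]{Xu20}
Q.~Xu, \emph{Vector-valued Littlewood--Paley--Stein theory for semigroups II}, Int. Math. Res. Not. IMRN (2020), no.~21, 7769--7791.

\end{thebibliography}

\end{document}
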